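\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\motion}{motion}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\diag}{diag}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the optimal motion bound for primitive coherent configurations of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
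\maketitle

\begin{abstract}
The motion of a coherent configuration is the least number of vertices moved by a non-identity automorphism. Kivva showed that primitive coherent configurations of rank 4 on $n$ vertices, other than Johnson and Hamming schemes, have motion at least $\gamma_4n$ for a very small constant $\gamma_4>0$.

We find the optimal constant for large $n$: the motion exceeds $n/2$, and infinitely many examples have motion at most $n/2+n^{3/4}$. We also extend the optimal constant to every bounded rank: the motion is at least $(1/2-o(1))n$ unless the configuration is a Cameron sandwich in the sense of Eberhard. The proofs use only counting and linear algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motion. The optimal constant. Our main results}

The \emph{minimal degree} of a permutation group of degree $n$ is the smallest size of the support of a non-identity element (it is $n$ for the trivial group). For a combinatorial structure $\X$ we write $\motion(\X)$ for the minimal degree of $\Aut(\X)$.

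Liebeck and Saxl \cite{LS} proved that primitive groups of minimal degree below $n/3$ are Cameron groups, and Guralnick and Magaard \cite{GM} classified those of minimal degree below $n/2$; see also \cite{BG}. These results depend on the Classification of Finite Simple Groups. Babai conjectured that a linear bound persists for primitive coherent configurations, whose automorphism groups need not even be transitive. In rank 3 he obtained the bound $n/8$ for $n\ge29$ \cite{Ba14}. Our starting point is the next case.

\begin{theorem}[Kivva \cite{Ki}]\label{thm-kivva}
For some $\gamma_4>0$, all primitive coherent configurations of rank $4$ other than Johnson and Hamming schemes have motion at least $\gamma_4n$.
\end{theorem}

The argument in \cite{Ki} yields a constant no larger than $10^{-26}$. We show that for large $n$ the correct constant is $1/2$.

\begin{theorem}[Main, rank 4]\label{thm-four}\leavevmode
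\begin{enumerate}[(a)]
\item There exists $n_0$ such that every primitive coherent configuration $\X$ of rank $4$ on $n\ge n_0$ vertices is a Johnson scheme, is a Hamming scheme, or satisfies
\[\motion(\X)>n/2.\]
\item For every $n=16^h$ with $h\ge2$ there is a primitive association scheme of rank $4$ on $n$ vertices, neither Johnson nor Hamming, with motion at most $n/2+n^{3/4}$.
\end{enumerate}
\end{theorem}

The constant does not deteriorate for higher ranks. The exceptions are the Cameron sandwiches (Definition~\ref{def-sandwich}).

\begin{theorem}[Main, bounded rank]\label{thm-bounded}
For all $r$ and $\varepsilon>0$ there exists $n_0$ such that every primitive coherent configuration $\X$ of rank at most $r$ on $n\ge n_0$ vertices is a Cameron sandwich or satisfies
\[\motion(\X)\ge(1/2-\varepsilon)n.\]
\end{theorem}

The examples in Theorem~\ref{thm-four}(b) show that $1/2$ cannot be increased here either. The statement also fails if $n_0$ is required to be independent of $r$ (Section~\ref{sec-summary}). A weaker structural conclusion survives slightly past the threshold.

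\begin{theorem}\label{thm-stable}
For every $r\ge4$ there exists $\varepsilon_r>0$ such that every sufficiently large primitive coherent configuration of rank $r$ with motion at most $(1/2+\varepsilon_r)n$ refines a full Cameron scheme $\mathfrak C(m,s,d)$ with $2\le sd<r$.
\end{theorem}

\subsection{Coherent configurations: earlier work and conjectures}

In Babai's conjecture (see \cite{Ki}) the exceptions were the Cameron schemes. Eberhard \cite{Eb} refuted this version, already in bounded rank, and proposed Cameron sandwiches as the right class of exceptions. Eberhard and Muzychuk \cite{EM} proved that primitive symmetric fusions of tensor powers of large Johnson schemes are sandwiches.

For distance-regular graphs of bounded diameter, Kivva \cite{Ki1,Ki2} proved a linear bound with a constant depending on the diameter. Pyber and Skresanov \cite{PS} proved the bound $\Omega(n/\log^6n)$ for all diameters at least 3. Both results exclude Johnson, Hamming and crown graphs. The related problem of bounding $|\Aut(\X)|$ was studied by Babai \cite{Ba81} and by Sun and Wilmes \cite{SW}; a recent preprint \cite{DGMN} gives a quasipolynomial bound for strongly regular graphs, with the usual exceptions. Our proofs do not use these results or Theorem~\ref{thm-kivva}.

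\subsection{Sharp motion bounds: the main tools}

The combinatorial tool is Babai's observation \cite{Ba81,Ba14} that a vertex $x$ fixed by an automorphism $g$ cannot \emph{distinguish} $u$ from $gu$:
\begin{equation}\label{eq-basic}
c(x,u)=c(x,gu).
\end{equation}
As in \cite{Ba14,Ki}, it is paired with expansion estimates. Our spectral tool is that bounded positive semidefinite matrices in the adjacency algebra are almost constant on well-expanding colors. The structural tool is a clique argument in the tradition of \cite{BL,Me,SW}, which we apply to the union of all poorly expanding colors.

We also use the absolute bound argument of \cite{DGS} and the raising and lowering operators of \cite{Te}. The almost orthogonal decomposition in Lemma~\ref{lem-indep} was suggested by the asymptotically free decompositions of \cite{CH}.

\subsection{Outline of the proof and organization of the paper}

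After the preliminaries of Section~\ref{sec-prelim}, we study an automorphism fixing asymptotically at least half of the vertices. Section~\ref{sec-mixing} shows that, in rank at least 4, some color expands poorly. In Section~\ref{sec-stars} the largest cliques formed by such colors become a ground set, and vertices become subsets of it. Section~\ref{sec-sets} proves that these subsets are exactly the vertices of a Cameron scheme.

The configuration may still be finer than a sandwich. In Section~\ref{sec-sandwich} we show that an additional splitting of colors can have at most half of its variance on the fixed vertices, whereas a trace identity shows that the fixed vertices carry their fair share of it. So no splitting occurs if more than half of the vertices are fixed.

The examples are built in Section~\ref{sec-examples}, the main theorems are deduced in Section~\ref{sec-together}, and Section~\ref{sec-summary} lists what remains open.

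\section{Preliminaries}\label{sec-prelim}

\subsection{Coherent configurations}

A \emph{homogeneous coherent configuration} $\X=(V,c)$ of rank $r$ is a surjective coloring $c:V\times V\to\{0,\dots,r-1\}$ with three properties. Color 0 is the diagonal, the transpose of a color $i$ is a color $i^*$, and the span $\A$ of the adjacency matrices $A_i$ of the colors is closed under multiplication. Put $n=|V|$, $N_i(u)=\{v:c(u,v)=i\}$, $k_i=|N_i(u)|$, and
\[M_i=A_i/k_i,\qquad \Pi=I-J/n,\]
where $J$ is the all-ones matrix. The projection $\Pi$ commutes with $\A$. For a set $\JJ$ of colors, $A_\JJ$, $N_\JJ$ and $k_\JJ$ refer to their union. Norms are Euclidean for vectors and operator norms for matrices.

The configuration is \emph{primitive} if the digraph of each color $i\ne0$ (a \emph{constituent}) is strongly connected. Distances in a constituent depend only on colors, so its diameter is then less than $r$. A function of pairs is \emph{determined} if it depends only on their color.

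\subsection{Johnson, Hamming and Cameron schemes}

\begin{definition}\label{def-sandwich}
Let $\Gamma_1,\dots,\Gamma_d$ be disjoint sets of size $m\ge2s$, and let $V$ consist of the subsets of their union with $s$ elements in each $\Gamma_p$. Put $e_p(u,v)=|(u\setminus v)\cap\Gamma_p|$. The multiset $\{e_1,\dots,e_d\}$ is the \emph{shape} of $(u,v)$, and its sum is the \emph{level}. Coloring by shapes gives the \emph{full Cameron scheme} $\mathfrak C(m,s,d)$.

A coherent configuration \emph{refines} $\mathfrak C(m,s,d)$ if its vertex set can be identified with $V$ so that the shape is determined. It is a \emph{Cameron sandwich} \cite{Eb} if, in addition, the color depends only on the vector $(e_1,\dots,e_d)$.
\end{definition}

Johnson and Hamming schemes are the full Cameron schemes with $d=1$ and $s=1$, respectively. Recall that the Johnson graph $J(m,e)$, $m\ge2e$, has eigenvalues $(e-j)(m-e-j)-j$ for $0\le j\le e$ \cite[Theorem 9.1.2]{BCN}. In particular, for $e\geq1$ its spectral gap is $m$.

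\subsection{Asymptotic conventions}\label{sec-conv}

Throughout Sections~\ref{sec-mixing}--\ref{sec-sandwich} we work with a sequence of primitive coherent configurations of fixed rank $r\ge3$ with $n\to\infty$. Each has an automorphism $g\ne1$, and the proportion of vertices fixed by $g$ tends to a limit
\[\beta\ge1/2.\]
The diameter bound gives $k_i\to\infty$ for $i\ne0$. We pass to subsequences freely, so that finitely many bounded parameters converge, and we discard initial terms. All estimates are uniform in the vertices and other objects involved. We write $x\approx y$ for $x-y=o(1)$ (in norm, for vectors), and $x\sim y$ for $x/y\to1$. A function is \emph{nearly determined} if it is within $o(1)$ of a determined function.

\section{Mixing colors and kernels}\label{sec-mixing}

\begin{definition}
A color $i$, and any pair of that color, is \emph{mixing} if $\|M_i\Pi\|\to0$. A \emph{kernel} is a nearly determined real positive semidefinite $V\times V$ matrix with entries $O(1)$.
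\end{definition}

We may assume that $\|M_i\Pi\|=\Omega(1)$ for all non-mixing colors.

\begin{lemma}\label{lem-kernel}
If a kernel $K$ has mean entry $\bar K$, then $K(u,v)\approx\bar K$ for all mixing pairs.
\end{lemma}
\begin{proof}
The mean of $K$ on color $i$ differs from $\bar K$ by $|\tr(KM_i\Pi)|/n\le\|M_i\Pi\|\tr(K)/n$.
\end{proof}

\begin{lemma}\label{lem-detect}
There is a kernel with non-negative entries and mean $o(1)$ which is $\Omega(1)$ on all non-mixing pairs.
\end{lemma}
\begin{proof}
It suffices to treat one non-mixing color $i$ and add up the resulting kernels. Write $M_i\Pi=H_1+\sqrt{-1}H_2$ with $H_1,H_2\in\A$ Hermitian. One of them has an eigenvalue of modulus $\Omega(1)$. Let $E\in\A$ be the projection onto its eigenspace, and let $h$ be the rank of $E$. Then $EJ=0$, and $C=nE/h$ is a Gram matrix of unit vectors. Its entry $C_i$ on color $i$ satisfies $|C_i|=|\tr(EM_i)|/h=\Omega(1)$.

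For $j\ne0$ we have $C_j\ne1$, since otherwise primitivity would give $C=J$. So the entrywise product of the matrices $C-C_jJ$, $j\neq0$, is a non-zero multiple of $I$. Comparing ranks, $n\le(h+1)^{r-1}$. The matrix with entries $|C(u,v)|^2$ is a kernel with mean $1/h=o(1)$.
\end{proof}

\begin{lemma}\label{lem-allmix}
If all non-zero colors are mixing, then $r=3$ and $\beta=1/2$.
\end{lemma}
\begin{proof}
Choose $i\ne0$ with $k_i\le n/(r-1)$, and let $S$ be the support of $g$. Since $\ip{\one_S}{M_i\one_S}=|S|^2/n+o(|S|)$, some $u\in S$ has at least $(\beta-o(1))k_i$ fixed vertices in $N_i(u)$. These also lie in $N_i(gu)$. Lemma~\ref{lem-kernel} for $A_iA_i^T/k_i$ gives $|N_i(u)\cap N_i(gu)|/k_i\approx k_i/n$. Hence $\beta\le1/(r-1)$.
\end{proof}

\section{Reduction to the case of a set system}\label{sec-stars}

From here to the end of Section~\ref{sec-sandwich}, assume that some non-zero color is not mixing. Such colors form a regular undirected graph $Y$. Let $k_Y$ be its degree and $D$ its clique number.

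\begin{proposition}\label{prop-stars}
We have $D=\Theta(k_Y)=o(n)$. There are a bounded integer $t\ge2$ and a $g$-invariant family $\Gamma$ of cliques of $Y$, called \emph{stars}, with the following properties.
\begin{enumerate}[(a)]
\item Sending a vertex to the set of stars containing it identifies $V$ with a family of $t$-subsets of $\Gamma$, and $|u\cap v|$ is determined.
\item The sets $V_a=\{u:a\in u\}$ satisfy $|V_a|\sim D$ and $|V_a\cap V_b|=o(D)$ for $a\ne b$.
\item Mixing pairs are disjoint. If $a\notin u$, then $(u,v)$ is mixing for all but $o(D)$ vertices $v\in V_a$.
\end{enumerate}
\end{proposition}
\begin{proof}
Lemma~\ref{lem-detect} gives $k_Y=o(n)$. So the kernel $A_Y^2/k_Y$ has mean $o(1)$, and distinct non-adjacent vertices have $o(k_Y)$ common neighbors. Consequently a vertex outside a maximal clique has $o(k_Y)$ neighbors in it, and distinct maximal cliques share $o(k_Y)$ vertices.

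Fix $u$, and let $v_1,\dots,v_h$ be a largest independent set among its neighbors. Write the kernel of Lemma~\ref{lem-detect} as a Gram matrix of vectors $\zeta_v$. By Lemma~\ref{lem-kernel},
\[\Omega(h^2)\le\ip{\zeta_u}{\zeta_{v_1}+\dots+\zeta_{v_h}}^2\le O(h)+o(h^2),\]
so $h=O(1)$. The neighbors of $u$ adjacent to $v_j$ and to no other $v_{j'}$ form a clique, as otherwise two of them could replace $v_j$. Extend this clique, together with $u$ and $v_j$, to a maximal clique $C_j$. The $C_j$ cover all but $o(k_Y)$ neighbors of $u$. Thus $D=\Theta(k_Y)$, and every maximal clique through $u$ of size at least $D/2$ is one of the $C_j$.

Let $\lambda_i$ be the number of common $Y$-neighbors of a pair of color $i$. If $v\ne u$ lies in $C_j$ and in no other $C_{j'}$, then
\begin{equation}\label{eq-lambda}
\lambda_{c(u,v)}=|C_j|+o(D).
\end{equation}
Choose $0<\varepsilon<1/2$ so that no limit of $\lambda_i/D$ lies in $[1-2\varepsilon,1)$. Define a star to be a maximal clique of size at least $(1-\varepsilon)D$. By \eqref{eq-lambda}, stars have size $\sim D$. This proves (b) and (c).

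Let $\mathcal I$ be the set of colors of $Y$ with $\lambda_i\sim D$. By \eqref{eq-lambda}, $N_{\mathcal I}(u)$ differs from the union of the stars through $u$ in $o(D)$ vertices. Hence the number of stars through $u$ and $v$ is the integer nearest to $|N_{\mathcal I}(u)\cap N_{\mathcal I}(v)|/D$, and so it is determined. Let $t$ be its value for $u=v$. If a non-zero color also had value $t$, then by primitivity a star would contain all vertices. So the map in (a) is injective, which also forces $t\ge2$.
\end{proof}

Let $W$ be the $V\times\Gamma$ incidence matrix and $G=WW^T\in\A$. Note that $|\Gamma|\sim tn/D\to\infty$.

\begin{lemma}\label{lem-small}
If $T\in\A$ has entries $o(1)$ and absolute row sums $O(D)$, then $\|T\Pi\|=o(D)$. Moreover,
\begin{equation}\label{eq-W}
\|\Pi W\|^2\le D+o(D),\qquad\|(I-G/D)\Pi W\|^2=o(D).
\end{equation}
\end{lemma}
\begin{proof}
Expand $T$ in the matrices $M_i$. All coefficients are $O(D)$, and those of non-mixing colors are $o(D)$. This proves the first claim. It applies to $T=G^2/D-G$ by Proposition~\ref{prop-stars}(b). So each eigenvalue of $G\Pi$ is $o(D)$ or $D+o(D)$, which gives \eqref{eq-W}.
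\end{proof}

Let $\Phi$ and $\Psi\ne\emptyset$ be the sets of stars fixed and moved by $g$. Put
\[Z(u)=|u\cap\Psi|,\qquad z=\E Z\sim D|\Psi|/n,\qquad F=\{u:Z(u)=0\},\qquad S=V\setminus F,\]
where $u$ is uniformly random. Then $|S|\le zn$ and $\E Z^2\le tz$. Vertices in $F$ are fixed. A fixed vertex outside $F$ contains both $a$ and $ga$ for some $a\in\Psi$, so there are only $o(D|\Psi|)=o(n)$ such vertices. Thus $|F|/n\to\beta$.

\begin{lemma}\label{lem-one}
$\PP(Z=1)=\Omega(z)$.
\end{lemma}
\begin{proof}
Apply \eqref{eq-W} to $\one_\Psi$ minus its mean. This gives $\E Z^2-z^2\le z(1-z/t)+o(z)$. By Cauchy--Schwarz, $z^2\le(1/2+o(1))\E Z^2$. Together these give $\E Z^2\le\frac{2t}{t+1}z+o(z)$. Finally, $\PP(Z=1)\ge2z-\E Z^2$.
\end{proof}

\section{Case of a set system}\label{sec-sets}

Call $u,v$ \emph{adjacent} if $|u\cap v|=t-1$. Let $X$ be the resulting graph, and call its colors \emph{exchange colors}. They exist, since $u$ is adjacent to $gu$ when $Z(u)=1$. Denote the degree of $X$ by $tQ$.

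We write $u-a+b$ for $(u\setminus\{a\})\cup\{b\}$. A \emph{flag} is a pair $(u,a)$ with $a\in u$. Its \emph{line} is the set $L=u-a$, and $V_L$ denotes the set of vertices containing $L$.

\subsection{Flags and parts}

\begin{lemma}\label{lem-flags}
For every exchange color $j$ and flag $(u,a)$, we have $|N_j(u)\cap V_{u-a}|\sim k_j/t$.
\end{lemma}
\begin{proof}
Put $\tau_u(a)=|N_j(u)\cap V_{u-a}|/k_j$ for $a\in u$, and $\tau_u(a)=0$ otherwise. Row $u$ of $(I-M_j)W$ differs from $\tau_u$ by a vector with entries $O(1/k_j)$ and $\ell^1$-norm 1, hence of norm $o(1)$. So $\ip{\tau_u}{\tau_v}$ and $\ip{\tau_u}{\one_v}$ are nearly determined. For adjacent $u=L+a$ and $v=L+b$, the same then holds for $\tau_u(a)=1-\ip{\tau_u}{\one_v}$, for $\tau_v(b)$, and for
\[\sum_{a'\in L}(\tau_u(a')-\tau_v(a'))^2=\|\tau_u-\tau_v\|^2-\tau_u(a)^2-\tau_v(b)^2.\]
Some line has $|V_L|\to\infty$, so by the pigeonhole principle this sum is $o(1)$ for some pair, say of color $j_0$. Along every edge of color $j_0$, therefore, $\tau$ changes by $o(1)$ on the retained elements, and its value on the dropped element is $\approx\tau_0$ for a common $\tau_0$. From any flag $(u,a)$, a path of color $j_0$ and length less than $r$ leads to a vertex not containing $a$. Hence $\tau_u(a)\approx\tau_0$, and summing over $a\in u$ gives $\tau_0\approx1/t$.
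\end{proof}

Join $a,b\in\Gamma$ if $L+a$ and $L+b$ are vertices for some line $L$. The components $\Gamma_1,\dots,\Gamma_d$ of this graph are the \emph{parts}. As $X$ is connected, $s_p=|u\cap\Gamma_p|$ does not depend on $u$. So $d\le t$ and $|\Gamma_p|\sim s_pn/D$. Since $F\ne\emptyset$, each part is $g$-invariant. Put $\Phi_p=\Phi\cap\Gamma_p$ and $\Psi_p=\Psi\cap\Gamma_p$. By Lemma~\ref{lem-one} we can number the parts so that
\begin{equation}\label{eq-partone}
\PP(Z(u)=1\text{ and }u\cap\Psi_1\ne\emptyset)=\Omega(z).
\end{equation}

\begin{lemma}\label{lem-parts}
Let $f$ be a vector-valued function on $\Gamma$. If $\sum_{a\in u}f(a)$ varies by at most $\varepsilon\ge0$ on $V$, then $f$ varies by at most $2rt\varepsilon$ on each part.
\end{lemma}
\begin{proof}
Values at joined elements differ by at most $\varepsilon$. Following the exchanges along a shortest path in $X$, we see that every element is within distance $r-1$ of one of the $t$ elements of a given vertex. So each part has diameter at most $2rt$.
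\end{proof}

\subsection{Almost all exchanges are possible}

Fix a non-empty set $\JJ$ of exchange colors, and put
\[\rho_p=\frac{k_\JJ}{t|\Gamma_p|},\qquad R=\frac{Dk_\JJ}{t}\sim\rho_ps_pn.\]
There are $s_pn$ flags $(x,b)$ \emph{of part} $p$, that is, with $b\in\Gamma_p$. For $a\in\Gamma_p$, let $R_a$ consist of those with $x-b+a\in N_\JJ(x)$. By Lemma~\ref{lem-flags}, $|R_a|\sim R$, and every flag of part $p$ lies in $\sim\rho_p|\Gamma_p|$ of these sets. They turn out to be almost pairwise independent, with no exceptional pair.

\begin{lemma}\label{lem-indep}
For all distinct $a,b\in\Gamma_p$ we have $|R_a\cap R_b|/R\approx\rho_p$.
\end{lemma}
\begin{proof}
Let $\xi_a=\one_{R_a}/\sqrt R$. Give an edge $uv$ of $X$ the weight $w(u,v)=t(A_\JJ^TA_\JJ)(u,v)/k_\JJ\le t$. Define a bounded matrix $H$ on $\Gamma$ with zero diagonal by
\[H(a,b)=\frac1D\sum_{L:\ L+a,\,L+b\in V}w(L+a,L+b).\]
Fewer than $t$ common neighbors of $L+a$ and $L+b$ lie outside $V_L$. Hence $\ip{\xi_a}{\xi_b}\approx H(a,b)$ for $a\ne b$.

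The weighted Laplacian $\mathcal L$ of $X$ lies in $\A$, and $W^T\mathcal LW/D=\diag(\ell_a)-H$ for some numbers $\ell_a$. Therefore
\[T=W(\diag(\ell_a)-H)W^T=G\mathcal LG/D\in\A.\]
For an edge $(u,v)$ dropping $a$ we have $T(u,u)-T(u,v)=\ell_a+O(1)$. Each $a$ is dropped by edges of every exchange color. So, with $\ell=2+\max\ell_a$, the numbers $\ell-\ell_a$ are bounded. Add bounded, mutually orthogonal components in new coordinates to the $\xi_a$, obtaining vectors $\xi'_a$ with $\|\xi'_a\|^2=\ell-\ell_a$.

Regard $\xi'$ as a matrix with rows $\xi'_a$, and put $\Xi=\Pi W\xi'$ and $\eta=W^T\Xi/D$. Entrywise, $\Xi\Xi^T\approx\Pi(\ell G-T)\Pi$, so $\Xi\Xi^T$ is a kernel with mean zero. Lemma~\ref{lem-kernel} and Proposition~\ref{prop-stars} give
\[\ip{\eta_a}{\eta_b}\approx0\qquad(a\ne b).\]
By \eqref{eq-W}, the squared norms of the rows of $\Xi-W\eta=(I-G/D)\Pi W\xi'$ sum to $o(D|\Gamma|)=o(n)$. The Gram matrix of these rows is nearly determined, so \emph{every} row has norm $o(1)$. By Lemma~\ref{lem-parts}, $\xi'_a-\eta_a$ is constant on each part up to $o(1)$. Averaging over $\Gamma_p$ identifies the constant as the mean $\bar\xi_p$ of the $\xi_a$, $a\in\Gamma_p$. Thus $\ip{\xi_a-\bar\xi_p}{\xi_b-\bar\xi_p}\approx0$ for distinct $a,b\in\Gamma_p$.

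Finally, $\bar\xi_p\sim\rho_p/\sqrt R$ on every flag of part $p$. So $\ip{\xi_a}{\bar\xi_p}\approx\|\bar\xi_p\|^2\approx\rho_p$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem-equi}
On average over $a\in\Psi_1$, the set $R_a$ contains $(\beta+o(1))R$ flags $(x,b)$ with $x\in F$.
\end{lemma}
\begin{proof}
Let $M=A_\JJ/k_\JJ-(1-1/t)I$. By Lemma~\ref{lem-flags}, $MW$ has entries $o(1)$. Lemma~\ref{lem-small} applies to $MG$ and gives $\|M\Pi W\|^2=\|MG\Pi M^T\|=o(D)$. The function $Z_1=W\one_{\Psi_1}$ has mean $z_1=\Theta(z)$ by \eqref{eq-partone}. So $MZ_1$ has mean $z_1/t$ and differs from this constant by a vector of squared norm $o(zn)$. Sum over $S$, using $|S|\le zn$, and subtract from the sum over $V$. We get
\[\ip{\one_F}{MZ_1}=|F|z_1/t+o(zn)\sim\beta D|\Psi_1|/t.\]
Since $Z_1$ vanishes on $F$, the total number of flags in question is $k_\JJ\ip{\one_F}{MZ_1}$.
\end{proof}

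\begin{proposition}\label{prop-almost}
All $s_p$ have the same value $s$, and $|\Gamma_p|\sim Q$ for all $p$. Every exchange color has degree $\Omega(Q)$. If $\beta>1/2$, there is only one exchange color.
\end{proposition}
\begin{proof}
The sets $R_a$ and $R_{ga}$ contain the same flags $(x,b)$ with $x\in F$. So the last two lemmas give $\beta\le\lim\rho_1$ for every $\JJ$. Thus each exchange color has degree at least $(\beta-o(1))t|\Gamma_1|$. Their total degree is at most $(1+o(1))t|\Gamma_1|$, which proves the claims about colors.

Now let $\JJ$ contain all exchange colors, and suppose $\rho=\lim\rho_1<1$. Count the flags of part 1 outside $R_a\cup R_{ga}$, on average over $a\in\Psi_1$. The same lemmas give $\beta(1-\rho)\le(1-\rho)^2$. Hence $\beta=\rho=1/2$, and $R_a\triangle R_{ga}$ contains a proportion $\approx1/2$ of the flags of part 1. But $R_a$ and $R_{ga}$ agree on the flags $(x,b)$ with $x-b\subseteq\Phi$ and $b\ne a,ga$. By \eqref{eq-partone} these form a proportion $1/2+\Omega(1)$, a contradiction. So $\rho_1\to1$.

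It remains to transfer this to the other parts. We know that $s_p\rho_p\sim QD/n$ for all $p$; in particular $\rho_p=\Omega(1)$. Let $h(x,v)$ count the neighbors $y$ of $x$ with $|y\cap v|=|x\cap v|+1$. It is determined, and it equals the number of pairs $(a',b')\in(x\setminus v)\times(v\setminus x)$ with $x-a'+b'\in V$. For an edge $u=L+a$, $v=L+b$ with $a,b\in\Gamma_p$, consider the bounded determined quantity
\[\Delta(u,v)=\frac1D\sum_{x:\ |x\cap u|=1,\ x\cap v=\emptyset}\bigl(h(x,v)-h(x,u)\bigr).\]
Here $x$ runs over all but $o(D)$ vertices of $V_a$, and the summand counts pairs of two kinds.

Pairs with $a'=a$ contribute $\approx s_p\rho_p$. Indeed, by Lemma~\ref{lem-indep}, for each $b'\in v\cap\Gamma_p$ there are $\sim\rho_pD$ lines $L'$ with $L'+a,L'+b'\in V$. Pairs with $a'\ne a$ and $b'=b$ contribute $\approx|V_a\cap V_b|Q/D$, as one sees by first choosing the vertex $x-a'+b$. By Lemma~\ref{lem-indep} again, each ordered pair of distinct $a,b\in\Gamma_p$ arises from $\sim\rho_pD$ edges. So the mean of $|V_a\cap V_b|$ over the directed edges of part $p$ is $(1+o(1))(s_p-1)D/|\Gamma_p|$, and the mean of $\Delta$ is $\approx(2s_p-1)\rho_p$.

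By Lemma~\ref{lem-flags}, colors have asymptotically the same distribution on the edges of each part. So the limit of $(2s_p-1)\rho_p$ is independent of $p$. The same holds for $s_p\rho_p$, hence for $\rho_p$ and $s_p$.
\end{proof}

\subsection{All exchanges are possible}

\begin{theorem}\label{thm-refine}
$\X$ refines $\mathfrak C(m,s,d)$, where $m=|\Gamma_1|$ and $sd=t\ge2$.
\end{theorem}
\begin{proof}
Call a set \emph{admissible} if it has $s$ elements in each part. All but $o(m)$ admissible supersets of a line are vertices. Replacing elements one at a time, we see that
\begin{equation}\label{eq-most}
\text{almost all admissible supersets of any subset of a vertex are vertices.}
\end{equation}

\noindent\textbf{Step 1.} All lines have the same number of vertices, and all parts have size $m$.

Fix an exchange color $j$ and a flag $(u,a)$ of part $p$. Of the $\Omega(m)$ vertices $v=u-a+b\in N_j(u)$, all but $o(m)$ satisfy $u-a'+b\in V$ for every $a'\in u\cap\Gamma_p$. Such an edge has exactly $|V_{u-a}|-2+(s-1)$ common neighbors. This number is determined, so $|V_L|=Q+1$ for all lines.

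The row sums $\sum_{a\in u}|V_a|$ of $G$ are constant. By Lemma~\ref{lem-parts}, $|V_a|$ equals $D_p=sn/|\Gamma_p|$ on $\Gamma_p$. For the edge just chosen, the number of $x$ with $|x\cap u|>|x\cap v|$ is determined, and by \eqref{eq-most} it equals
\[D_p-|V_a\cap V_b|=D_p-(s-1+o(1))D/m.\]
Hence $D_p-D_1=o(D/m)$, and so the integer $|\Gamma_p|-m$ is $o(1)$. From now on let $D$ denote the common size $sn/m$ of the stars.

\smallskip\noindent\textbf{Step 2.} Every admissible set is a vertex.

Each line has exactly $\delta=m-s-Q=o(m)$ admissible supersets outside $V$. Admissible sets are connected by exchanges, so it suffices to rule out $\delta>0$.

For $a\notin x$, let $\nu(x,a)$ count the $b\in x$ such that $x-b+a$ is admissible but not a vertex; put $\nu(x,a)=0$ for $a\in x$. Each row of $\nu$ sums to $s\delta$ on each part. Each column sums to $s(n-D)-DQ=D\delta$. Let $B$ agree with $\nu W^T$ on mixing pairs and vanish elsewhere. On mixing pairs $B(x,v)=ds^2-h(x,v)$, so $B\in\A$. By Proposition~\ref{prop-stars}(c), each row of $B$ is within $o(\delta D)$ of the corresponding row of $\nu W^T$ in the $\ell^1$-norm. Also $\|B\Pi\|=o(\delta D)$.

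Let $f$ be $\one_\Psi$ minus its mean on each part. Then $Wf=Z-z$, and $W^TWf=Df+o(D)$ entrywise by \eqref{eq-most}. Hence
\[(B(Z-z))(x)=D\Bigl(\sum_{a\in\Psi}\nu(x,a)-\delta z\Bigr)+o(\delta D).\]
The sum of the left side over $S$ is $o(\delta Dzn)$. Since $\sum_x\sum_{a\in\Psi}\nu(x,a)=\delta zn$, we get
\[\sum_{x\in F}\sum_{a\in\Psi}\nu(x,a)=\delta z|F|+o(\delta zn)\sim\beta\delta D|\Psi|.\]
So some $a\in\Psi$ has $\sum_{x\in F}\nu(x,a)\ge\delta D/3$.

The matrix $K=B^TB/(\delta D)$ is a kernel with mean $O(\delta D/n)=o(1)$. By Lemma~\ref{lem-kernel} and Proposition~\ref{prop-stars}, its mean on $V_a\times V_{ga}$ is $o(1)$. However, $\nu(x,ga)=\nu(x,a)$ for $x\in F$, so that mean is at least
\[\frac{1-o(1)}{\delta D}\sum_{x\in F}\nu(x,a)^2\ge\frac13-o(1).\]
This is a contradiction.

\smallskip\noindent\textbf{Step 3.} Shapes are determined.

This is standard (cf.\ \cite{EM}). Levels are determined, and we induct on the level. The neighbors of $v$ closer to $u$ realize exactly the partitions obtained from the shape of $(u,v)$ by deleting a box. These determine the shape, except that they do not separate $(2)$ from $(1,1)$. In those two cases the numbers of such neighbors are 4 and 2.
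\end{proof}

\section{Case of a refinement of a Cameron scheme}\label{sec-sandwich}

In this section $\beta>1/2$. Thus $X$ is a single color, and any determined quantity is the same on all of its edges. We prove the following.

\begin{theorem}\label{thm-sandwich}
If $\beta>1/2$, then $\X$ is a Cameron sandwich.
\end{theorem}

Put $\phi_p=\lim|\Phi_p|/m$, so that $\beta=\prod_p\phi_p^s$. Let $l(i)$ be the level of color $i$, and write $u_p=u\cap\Gamma_p$.

\subsection{Every color is dense in its level}

\begin{lemma}\label{lem-uniform}
Fix $x$, and let $u$ be uniformly random in $N_i(x)$.
\begin{enumerate}[(a)]
\item $\PP(a\notin u)=l(i)/t$ for $a\in x$, and $\PP(b\in u)=l(i)/(d(m-s))$ for $b\notin x$.
\item $\PP(e_p(x,u)=e)$ is $1/d$ times the number of entries $e$ in the shape of $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y=x-a+b$ with $a,b\in\Gamma_p$. The difference $\PP(a\in u)-\PP(b\in u)=\E(|x\cap u|-|y\cap u|)$ is the same for all edges. Together with $|u_p|=s$, this shows that $\PP(a\in u)$ is constant on $x$ and on its complement, which gives (a).

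Let $e<s$. The event that $e_p(x,u)=e$, $a\in u$ and $b\notin u$ can be read off from the shapes of $(x,u)$ and $(y,u)$. So its probability is the same for all edges. Summing over $a,b$ gives $(s-e)(m-s-e)\PP(e_p=e)$. Hence the distribution of $e_p$ is independent of $p$, which gives (b).
\end{proof}

\begin{lemma}\label{lem-dense}
$k_i=\Theta(m^{l(i)})$ for every color $i$.
\end{lemma}
\begin{proof}
Otherwise choose $j$ of least level $l$ with $k_j=o(m^l)$. Let $v\in N_j(x)$ and $b\in v$. If $b\in x$, then $V_{v-b}$ has only $O(1)$ vertices at level $l$ from $x$. If $b\notin x$, then $V_{v-b}$ contains a vertex of some $N_i(x)$ with $l(i)=l-1$. By double counting, that vertex has $O(k_j/k_i)=o(m)$ neighbors in $N_j(x)$. So $v$ has $o(m)$ neighbors in $N_j(x)$. Counting again, for each edge only $o(k_j)$ vertices $x$ have both of its ends in $N_j(x)$.

Let $(x,v)$ be a random pair of color $j$. By \eqref{eq-basic}, we obtain $\PP(x\in F,\,Z(v)=1)=o(z)$. Lemma~\ref{lem-uniform}(a), applied to $j$ and to $j^*$, now gives
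\begin{align*}
(\beta+o(1))\frac ltz=\E[\one_F(x)Z(v)]&\le\E\bigl[|(v\setminus x)\cap\Psi|\,\one_{Z(v)\ge2}\bigr]+o(z)\\
&=\frac lt\bigl(z-\PP(Z=1)\bigr)+o(z).
\end{align*}
For a random admissible set, $\PP(Z=1)\ge z\,\PP(Z=0)$. Hence $\beta\le1-\beta$, a contradiction.
\end{proof}

\subsection{Sampling and averaging}

Define vectors $\psi_u$, indexed by pairs $(x,i)$, by $\psi_u(x,i)=A_i(x,u)/\sqrt{k_i}$. Their Gram matrix $K$ lies in $\A$, is non-negative, and has diagonal $r$. It is constant on the edges of $X$. So for every line $L$,
\begin{equation}\label{eq-simplex}
\Bigl\|\sum_{u\in V_L}\alpha_u\psi_u\Bigr\|^2\le r\sum_{u\in V_L}\alpha_u^2\qquad\text{whenever }\sum_{u\in V_L}\alpha_u=0.
\end{equation}

A \emph{weight} is a bounded function $\lambda:\Gamma\to[0,\infty)$ with mean 1 on each part. For a set $M$ put $\lambda(M)=\prod_{a\in M}\lambda(a)$. Let $y$ be a subset of a vertex. Denote by $q_i^\lambda(x,y)$ the mean of $\lambda(u\setminus y)A_i(x,u)$ over the vertices $u\supseteq y$ with $u\setminus y$ disjoint from $x$. We omit $\lambda$ when $\lambda=1$. These means vanish unless $|x\cap y|=t-l(i)$. By Lemma~\ref{lem-dense}, this condition leaves $O(k_i)$ vertices $x$ for each $y$.

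\begin{lemma}\label{lem-sample}
For every weight $\lambda$ and every $y$, we have $\sum_x|q_i^\lambda(x,y)-q_i(x,y)|=o(k_i)$.
\end{lemma}
\begin{proof}
Choose the elements $b_1,b_2,\dots$ of $u\setminus y$ at random, in order, and write
\[\lambda(u\setminus y)-1=\sum_j\lambda(b_1)\cdots\lambda(b_{j-1})(\lambda(b_j)-1).\]
Given all the other elements, $\lambda(b_j)-1$ has mean $O(1/m)$. So \eqref{eq-simplex} shows that the vector $\E_{u\supseteq y}(\lambda(u\setminus y)-1)\psi_u$ has norm $O(m^{-1/2})$. Its $(x,i)$-coordinate is $(q_i^\lambda-q_i+O(1/m))/\sqrt{k_i}$. Apply Cauchy--Schwarz over the $O(k_i)$ relevant vertices $x$.
\end{proof}

For a $V\times V$ matrix $B$, let $\bar B(x,u)$ be the mean of $B(x,v)$ over all $v$ with $v\cap x=u\cap x$. The next lemma concerns only the graph $X$ and holds for any fixed $s,d$ and large $m$.

\begin{lemma}\label{lem-average}
If a linear space of matrices is closed under restriction to a level and under right multiplication by the adjacency matrix of $X$, then it is closed under $B\mapsto\bar B$.
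\end{lemma}
\begin{proof}
The graph induced on the vertices at level $l$ from $x$ is a disjoint union, over vectors $(e_p)$ with sum $l$, of Cartesian products of the graphs $J(s,e_p)$ and $J(m-s,e_p)$. Its eigenvalues are $lm+O(1)$ on functions of $u\cap x$, and at most $(l-1)m+O(1)$ on their orthogonal complement. So the averaging is a polynomial in its adjacency operator, and the polynomial is the same for all $x$.
\end{proof}

\begin{lemma}\label{lem-kappa}
There is a function $\kappa$ such that $K(u,v)\approx\kappa(u\cap v)$ for all $u,v$.
\end{lemma}
\begin{proof}
Fix $y\subsetneq x$. The set $C=\{u:u\cap x=y\}$ induces a product of Johnson graphs, with spectral gap $m-s$. By the dual form of \eqref{eq-simplex}, $K(x,\cdot)$ has variance $O(1/m)$ on every $V_L$. Hence it has variance $O(1/m)$ on $C$.

By Lemma~\ref{lem-average}, $\bar A_i\in\A$. So $N_i(x)$ has the same density in all sets of the form $C$ that it meets, and this density is $\Omega(1)$ by Lemma~\ref{lem-dense}. Therefore $K(x,\cdot)$ varies by only $o(1)$ on all of $C$. If $x\cap u=x'\cap u'=y$, choose $w$ with $w\cap x=w\cap x'=y$. Then $K(x,u)\approx K(x,w)\approx K(x',w)\approx K(x',u')$.
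\end{proof}

\subsection{A trace identity}

Fix a vertex $x$ and a part $p$. Let $\one_i$ be the indicator of $N_i(x)$, and let $P$ be the orthogonal projection onto the span of the $\one_i$. Thus $\tr(PT)=\sum_i\ip{\one_i}{T\one_i}/k_i$.

View $\mathbb R^V$ as a tensor product over the parts. In factor $p$, the \emph{sphere of radius} $e$ is the set of $u_p$ with $|x_p\setminus u_p|=e$. Let $\sigma_e$ be its indicator, normalized to unit length. Let $I_e$ be the projection onto functions supported on this sphere, and let $E_e=\sigma_e\sigma_e^T$. Both act as the identity on the other factors. Note that $E_e\le I_e$ and $E_0=I_0$. By Lemma~\ref{lem-uniform}(b), the number
\[\omega_e=\tr(PI_e)-\tr(PI_0)\]
is an integer multiple of $1/d$ and does not depend on $x$ or $p$.

\begin{lemma}\label{lem-trace}
We have $\tr(P(I_e-E_e))=\omega_e$. Further, let $\lambda$ be a weight equal to $1$ on $\Gamma_p$, and let $\Lambda$ be the diagonal matrix with entries $\lambda(u\setminus x)$. Then $\tr(P\Lambda(I_e-E_e))\approx\omega_e$ for all but $o(n)$ vertices $x$.
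\end{lemma}
\begin{proof}
Let $(Uf)(u)$ be the sum of $f$ over the neighbors of $u$ that are closer to $x$. By coherence, $U$ and $U^T$ preserve the span of the $\one_i$, so $U$ commutes with $P$. Also $U$ is a sum of operators acting on single factors. For $e<s$ let $T=\sigma_e\sigma_{e+1}^T$, acting on factor $p$. Counting neighbors between consecutive spheres gives
\[TU-UT=\gamma(E_e-E_{e+1}),\qquad\gamma=(e+1)\sqrt{(s-e)(m-s-e)}.\]
By cyclicity of the trace,
\begin{equation}\label{eq-trace}
\gamma\tr\bigl(P\Lambda(E_e-E_{e+1})\bigr)=\tr\bigl(P(U\Lambda-\Lambda U)T\bigr).
\end{equation}
For $\Lambda=I$ this yields $\tr(PE_e)=\tr(PI_0)$ for all $e$, which is the first claim.

In general, the value of $(U^T\Lambda-\Lambda U^T)\one_i$ at $u$ is bounded by
\[O(m)\sum_{a\in u\cap x}|q_i^\lambda(x,u-a)-q_i(x,u-a)|.\]
There are $O(n/m)$ lines, and each occurs here for at most $t$ vertices $u$. By Lemma~\ref{lem-sample}, the squared norm of this vector is $o(mk_i)$ on average over $x$. So for almost all $x$ the right side of \eqref{eq-trace} is $o(\sqrt m)$, and $\tr(P\Lambda E_e)\approx\tr(P\Lambda I_0)$ for all $e$.

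Finally, grouping the vertices $u$ by $y=u\cap x$ bounds $|\tr(P\Lambda I_e)-\tr(PI_e)|$ by
\[O(1)\sum_i\ \sum_{y\subseteq x,\ |y|=t-l(i)}|q_i^\lambda(x,y)-q_i(x,y)|.\]
By Lemma~\ref{lem-sample} this is $o(1)$ on average over $x$.
\end{proof}

Thus $\omega_e\ge0$, with equality exactly when $c(x,u)$ never changes as $u_p$ moves in the sphere of radius $e$. A \emph{slice} of $B\in\A$ is a matrix indexed by $(x_p,u_p)$, obtained from $B(x,u)$ by fixing $x$ and $u$ outside $\Gamma_p$.

\begin{lemma}\label{lem-slice}
Let $0\le e<s$, and suppose that $\omega_{e'}=0$ for all $e'>e$. Then every slice $f$ is constant on each level above $e$, and $\bar f$ is constant on level $e$.
\end{lemma}
\begin{proof}
On a level $e'>e$, the slice is a function of $x_p$ alone and, by transposition, of $u_p$ alone. Two adjacent $s$-sets are both at level $e'$ from some third one, so the slice is constant there.

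The span of the slices is closed under restriction to a level. It is also closed under left and right multiplication by the adjacency matrix $A$ of $J(m,s)$: multiply $B$ by the adjacency matrix of $X$, and note that the moves in other parts contribute a sum of slices. By Lemma~\ref{lem-average} with $d=1$, the span contains the restriction $f_0$ of $\bar f$ to level $e$. So $Af_0$ has a constant value $C$ on level $e+1$.

Write $f_0(x_p,u_p)=\varphi(x_p\setminus u_p,\,x_p\cap u_p)$. For all disjoint $M,M',y\subseteq\Gamma_p$ with $|M|=|M'|=e+1$ and $|y|=s-e-1$, we have shown that
\[\sum_{b\in M'}\sum_{a\in M}\varphi(M-a,\,y+b)=C.\]
Varying $M'$, each inner sum equals $C/(e+1)$. The inclusion matrix of $e$-sets in $(e+1)$-sets of an $(m-s+e)$-set has full column rank, since its Gram matrix is $(m-s)I$ plus the adjacency matrix of $J(m-s+e,e)$. Hence $\varphi=C/(e+1)^2$.
\end{proof}

\subsection{No color splits}

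\begin{proof}[Proof of Theorem~\ref{thm-sandwich}]
If all $\omega_e$ vanish, then Lemma~\ref{lem-slice} with $e=0$ shows that all slices, for all $p$, are constant on levels. Then $\X$ is a sandwich. Suppose instead that $e\ge1$ is largest with $\omega=\omega_e>0$. Then $\omega\ge1/d$.

Take $p=1$. Let $\mathcal Y$ be the family of sets with $s-e$ elements in $\Gamma_1$ and $s$ elements in each other part. For $y\in\mathcal Y$ put
\[\var(x,y)=\sum_i\frac{q_i(x,y)(1-q_i(x,y))}{k_i}.\]
If $y_1\not\subseteq x$, this vanishes by the maximality of $e$. If $y_1\subseteq x$, then $q_i(x,y)$ does not depend on the choice of $y_1$; this is Lemma~\ref{lem-slice} for $e<s$ and is trivial for $e=s$. So $q_i(x,y)$ is the mean of $\one_i$ over the whole sphere of radius $e$, and Lemma~\ref{lem-trace} reads
\begin{equation}\label{eq-var}
\sum_{y\in\mathcal Y}\var(x,y)=\omega',\qquad\sum_{y\in\mathcal Y}\lambda(y\setminus x)\var(x,y)\sim\omega',\qquad\text{where }\omega'=\omega\Big/\binom{m-s}e.
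\end{equation}
The first relation holds for all $x$ and the second for all but $o(n)$.

\smallskip\noindent\textbf{Case 1.} Assume $\beta=1$.

Take $u$ with $Z(u)=1$. If $x$ is at the same level from $u$ and $gu$ but distinguishes them, then $x$ contains a moved element outside $u$. By Lemma~\ref{lem-uniform}(a), there are $O(zk_i)=o(k_i)$ such $x$ with $c(x,u)=i$. The count is the same for every edge of $X$. By double counting, for each $x$ only $o(mk_i)$ edges join $N_i(x)$ to other vertices of the same level. The spectral gap of $J(m-s,e)$ now gives $\omega=o(1)$ in \eqref{eq-var}, a contradiction.

\smallskip\noindent\textbf{Case 2.} Assume $\beta<1$. Then $\phi_1<1$ by \eqref{eq-partone}.

Fix $y\in\mathcal Y$, and let $M$ range over the $e$-subsets of $\Gamma_1\setminus y$. Let $\tilde\psi_M$ be $\psi_{y\cup M}$ with the coordinates $(x,i)$, $x\cap M\ne\emptyset$, replaced by zero. Put
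\[\bar\psi(x,i)=q_i(x,y)/\sqrt{k_i},\qquad f_M=\tilde\psi_M-\bar\psi.\]
Then $\bar\psi\approx\E_M\tilde\psi_M$. For disjoint $M,M'$, Lemmas~\ref{lem-uniform}(a) and \ref{lem-kappa} give $\ip{\tilde\psi_M}{\tilde\psi_{M'}}\approx K(y\cup M,y\cup M')\approx\kappa(y)$. It follows that
\begin{equation}\label{eq-f}
\ip{f_M}{f_{M'}}\approx0\quad(M\cap M'=\emptyset),\qquad\|f_M\|^2\approx\|\tilde\psi_M\|^2-\kappa(y).
\end{equation}
For $M$ disjoint from $x$ we have $k_if_M(x,i)^2=A_i(x,y\cup M)(1-2q_i)+q_i^2$, which is linear in $A_i$. So by Lemma~\ref{lem-sample}, for any $V'\subseteq V$,
\begin{equation}\label{eq-favg}
\E_M\sum_{x\in V'}\sum_if_M(x,i)^2\approx\sum_{x\in V'}\var(x,y),
\end{equation}
whether $M$ is chosen inside $\Gamma_1$, inside $\Phi_1$ or inside $\Psi_1$. Write $v(y)=\sum_{x\in V}\var(x,y)$.

Let $y\subseteq\Phi$. Almost all $M\subseteq\Psi_1$ are disjoint from $gM$. For these, $f_M$ and $f_{gM}$ are almost orthogonal, yet they agree on all coordinates with $x\in F$. Hence
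\[4\sum_{x\in F}\sum_if_M(x,i)^2\le\|f_M+f_{gM}\|^2\approx\|f_M\|^2+\|f_{gM}\|^2.\]
Averaging with \eqref{eq-favg},
\begin{equation}\label{eq-half}
\sum_{x\in F}\var(x,y)\le\frac12v(y)+o(1)\qquad(y\subseteq\Phi).
\end{equation}
We now sum both sides over $y\subseteq\Phi$.

For the right side, fix a vertex $u$, choose an $e$-set $M\subseteq u_1$ at random and put $y=u\setminus M$. By Lemma~\ref{lem-uniform}(b), the mean of $\|\tilde\psi_M\|^2$ does not depend on $u$. Up to $o(1)$, the mean of $\kappa(y)$ is the mean of $K(u,w)$ over all $w$ with vector $(e,0,\dots,0)$, which does not depend on $u$ by the same lemma. Average \eqref{eq-f} over $u\in F$ and over $u\in V$, and use \eqref{eq-favg}. We find that $v(y)$ has the same mean, up to $o(1)$, over $y\subseteq\Phi$ as over all of $\mathcal Y$. By \eqref{eq-var}, $\sum_yv(y)=n\omega'=\Theta(|\mathcal Y|)$. Therefore
\[\sum_{y\subseteq\Phi}v(y)\sim\beta\phi_1^{-e}n\omega'.\]

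For the left side, use \eqref{eq-var} with $\lambda=(m/|\Phi_p|)\one_{\Phi_p}$ on the parts $p\ne1$. For $x\in F$ only sets $y\subseteq\Phi$ contribute, and $\lambda(y\setminus x)\le\phi_1^s/\beta+o(1)$. Therefore
\[\sum_{x\in F}\sum_{y\subseteq\Phi}\var(x,y)\ge(1-o(1))\beta^2\phi_1^{-s}n\omega'.\]
Now \eqref{eq-half} gives $\beta\le\phi_1^{s-e}/2\le1/2$, a contradiction.
\end{proof}

\section{Examples of rank 4}\label{sec-examples}

The matrix $C$ below is of the type used by Wallis \cite{Wa} and Fon-Der-Flaass \cite{FDF}. It is combined with correction terms in the manner of the product constructions for conference matrices \cite{Tu}.

\begin{proof}[Proof of Theorem~\ref{thm-four}(b)]
Let $E=\mathbb F_2^h$, $v=2^h$, $m=v^2$ and $n=m^2$. Choose a non-zero $\tau\in E$ and a set $S\subseteq E$ of size $v/2+1$. For each $p\in E$, choose a bijection $p'\mapsto\ell_{pp'}$ from $E\setminus\{p\}$ to the non-trivial characters of $E$. For $p\in S$ require that $\ell_{pp'}(\tau)=-1$ exactly when $p'\in S$. This is possible because $v/2$ characters take the value $-1$ at $\tau$.

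Define a symmetric matrix $C$ on $E^2$ by $C((p,a),(p',a'))=\ell_{pp'}(a)\ell_{p'p}(a')$ for $p\ne p'$, and zero for $p=p'$. Orthogonality of characters gives $C^2=v^2\,I\otimes(I-J/v)$. For $w\in E$, let $T_w$ be the matrix of translation by $w$, and let $\chi_w(a,a')=(-1)^{w\cdot(a+a')}$. The matrices $\chi_w/v$ are mutually orthogonal projections with sum $I$, and $\chi_0=J$. On $V=E^4$, with coordinates $(p,a,q,b)$, put
\[H=\sum_wI\otimes\chi_w\otimes T_w\otimes\chi_0+\sum_{w\ne0}T_w\otimes\chi_0\otimes I\otimes\chi_w+\sum_{w\ne0}C\otimes T_w\otimes\chi_w.\]
The three sums have entries $\pm1$ on three sets of pairs that partition $V^2$, and vanish elsewhere. These sets are $\{p=p'\}$, $\{p\ne p',\,q=q'\}$ and $\{p\ne p',\,q\ne q'\}$. The sums annihilate one another, and their squares are $n$ times complementary projections. So $H$ is a symmetric $\pm1$ matrix with $H^2=nI$.

Regard $V$ as an $m\times m$ grid with coordinates $(p,a)$ and $(q,b)$, and let $A_1$ join distinct vertices on a common grid line. The matrix $H$ equals 1 on all pairs within a grid line. Since $\|H\|=m$, the indicator of each grid line is an eigenvector with eigenvalue $m$. Hence $HJ=mJ$ and $H(A_1+2I)=m(A_1+2I)$. So $I,J,A_1,H$ span an algebra, and
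\[I,\qquad A_1,\qquad A_2=(J+H)/2-I-A_1,\qquad A_3=(J-H)/2\]
form an association scheme of rank 4. The graph $A_2$ has degree $(m-1)(m-2)/2$ and other eigenvalues $1\pm m/2$. The graph $A_3$ has degree $m(m-1)/2$ and other eigenvalues $\pm m/2$. As $m\ge16$, all three constituents are connected strongly regular graphs. The scheme is therefore primitive. It has no constituent of diameter 3, so it is neither Johnson nor Hamming.

Let $g$ add $\tau$ to the coordinate $a$ when $p\in S$, and fix the other vertices. It preserves $A_1$ and the first two sums in $H$. It preserves the third sum by the choice of the characters. Finally, $g$ moves $(v/2+1)v^3=n/2+n^{3/4}$ vertices.
\end{proof}

\section{Putting it all together}\label{sec-together}

\begin{proof}[Proof of Theorems~\ref{thm-bounded} and \ref{thm-stable}]
Rank 2 gives the sandwich with $s=d=1$. So a failure of Theorem~\ref{thm-bounded} produces a sequence of non-sandwiches as in Section~\ref{sec-conv}, with $\beta\ge1/2+\varepsilon$. This contradicts Lemma~\ref{lem-allmix} and Theorem~\ref{thm-sandwich}. A failure of Theorem~\ref{thm-stable} produces a sequence with $r\ge4$ and $\beta\ge1/2$. This contradicts Lemma~\ref{lem-allmix} and Theorem~\ref{thm-refine}; here $sd<r$ because there are $sd+1$ levels.
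\end{proof}

In rank 4, one more argument removes the error term.

\begin{proof}[Proof of Theorem~\ref{thm-four}(a)]
Take a sequence of counterexamples, each with an automorphism $g\neq1$ fixing at least $n/2$ vertices. By Lemma~\ref{lem-allmix} and Theorem~\ref{thm-refine}, $\X$ refines $\mathfrak C(m,s,d)$ with $t=sd\in\{2,3\}$. If $t=3$, the colors are the levels and $\X$ is Johnson or Hamming. So $t=2$, and $X$ is the lattice graph $L_2(m)$ or the triangular graph $T(m)$. Exactly one level consists of two colors. We have $\beta=1/2$, since otherwise Proposition~\ref{prop-almost} and Theorem~\ref{thm-sandwich} would give rank 3.

\smallskip\noindent\textbf{Case 1.} Level 1 consists of two colors.

By Lemma~\ref{lem-flags}, each of the four ordered pairs of these colors occurs on a path of length 2 between disjoint vertices. Level 2 is one color, so all four occur between any two disjoint vertices. Thus $X=T(m)$, and each occurs exactly once.

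Encode the color of $(\{a,b\},\{a,x\})$ by $f(a,b,x)=\pm1$, and consider the four paths from $\{a,b\}$ to $\{x,y\}$. The signs of their first steps sum to zero for all $x,y$, which forces $f(a,b,x)=-f(b,a,x)$. Likewise the second steps give $f(x,a,y)=-f(y,a,x)$. So $f$ is alternating. The products of the two signs also sum to zero, which now reads
\[(f(b,x,y)-f(a,x,y))\,(f(a,b,x)-f(a,b,y))=0.\]
Order $\Gamma$. By Ramsey's theorem there are $a<x<b<y$ on whose increasing triples $f$ is constant. For these the product equals 4, a contradiction.

\smallskip\noindent\textbf{Case 2.} Level 2 consists of colors 2 and 3, with $k_2\le k_3$.

If $a\notin x$, then some $w\in V_a$ is adjacent to $x$, and the neighbors of $w$ disjoint from $x$ are exactly the vertices of $V_a$ disjoint from $x$. So $\alpha_i=|N_i(x)\cap V_a|\geq1$ is a constant for $i=2,3$. The sum $\alpha_2+\alpha_3$ is $m-1$ for $L_2(m)$ and $m-3$ for $T(m)$. Put
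\[\rho=\frac{\alpha_2}{\alpha_2+\alpha_3},\qquad B=A_2-\rho(A_2+A_3).\]
Then $BW=0$, so $\rho=k_2/(k_2+k_3)\le1/2$. Also $B^T=\pm B$, so $W^TB=0$. We claim that $\alpha_3-\alpha_2\le\sqrt m$.

Let $\phi=\lim|\Phi_1|/m$, which is less than 1 by \eqref{eq-partone}, and let $\phi'=1/(2\phi)$. Choose $a\in\Phi$ such that the vertices of $V_a$ have their other element in $\Gamma_1$. The columns of $B$ indexed by $V_a$ form a regular simplex centered at zero, and have squared norm at most $\rho(1-\rho)n$. Hence the mean $\zeta$ of the columns indexed by $V_a\cap S$ satisfies
\[\|\zeta\|^2\le\rho(1-\rho)\frac nm\Bigl(\frac{\phi}{1-\phi}+o(1)\Bigr).\]
Modulo the column space of $W$, the vector $\one_F$ equals $\{b,b'\}\mapsto(\one_\Phi(b)-\phi)(\one_\Phi(b')-\phi')$, where $b\in\Gamma_1$. This function has squared norm $(\phi(1-\phi)\phi'(1-\phi')+o(1))n$. Since $W^T\zeta=0$,
\[\ip{\one_F}{\zeta}^2\le(2\phi-1+o(1))\rho(1-\rho)\frac{n^2}{4m}.\]
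On the other hand, averaging over pairs in $V_a$ shows that for any edge $uv$ at most $\rho^2n$ vertices $x$ have $c(x,u)=c(x,v)=2$. Fixed vertices outside $F$ have the form $\{b,gb\}$, so $|F|\ge n/2-O(m)$. By \eqref{eq-basic}, $\ip{\one_F}{\zeta}\le\rho^2n-\rho(n/2-O(m))$. Combining the two estimates,
\[1-2\rho-O(1/m)\le\sqrt{(2\phi-1+o(1))\frac{1-\rho}{\rho m}}.\]
As $\rho m\ge1$ and $\phi<1$, this first gives $\rho=\Omega(1)$, then $\rho\to1/2$, and finally $1-2\rho\le m^{-1/2}$. The claim follows.

Now count the vertices that distinguish an edge, either by level or by colors 2 and 3. For the latter we again average over pairs in $V_a$. With $\Delta=\alpha_3-\alpha_2$, the total is
\begin{align*}
2m+2\alpha_2\alpha_3&=\frac n2+\frac{2m+1-\Delta^2}{2}&&\text{for }L_2(m),\\
2(m-2)+\alpha_2\alpha_3&=\frac n2+\frac{3m-7-\Delta^2}{4}&&\text{for }T(m).
\end{align*}
Both numbers exceed $n/2$. Applied to an edge $(u,gu)$, this contradicts \eqref{eq-basic}.
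\end{proof}

\section{Summary and open questions}\label{sec-summary}

We have shown that $1/2$ is the optimal constant in the motion bound for large primitive coherent configurations of bounded rank. Two hypotheses remain.

The first is that $n$ is large, and our proof gives no explicit $n_0$. The strict inequality in Theorem~\ref{thm-four}(a) does need this hypothesis. The folded 7-cube defines a primitive scheme of rank 4 on 64 vertices, and a transposition of coordinates moves exactly 32 of them. We do not know whether the non-strict inequality needs it.

\begin{problem}
Does Theorem~\ref{thm-kivva} hold with $\gamma_4=1/2$ for all $n$?
\end{problem}

The second is that the rank is bounded. A known example from \cite{GM} shows that this cannot simply be dropped. A reflection in $O_6^-(2)$ moves 12 of the 27 vertices of the Schl\"afli graph. So the orbital configuration of $O_6^-(2)\wr S_d$ on $n=27^d$ points is primitive, has rank $\binom{d+2}2$, and has motion at most $4n/9$. One constituent is a Cartesian power of the Schl\"afli graph, so the wreath product is the full automorphism group. It has no normal subgroup $S_m^{d'}$ with $m\geq2$, and hence the configuration is not a Cameron sandwich. Powers of bounded configurations may be the only obstruction.

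\begin{problem}
Given $\varepsilon>0$, is there $m_0$ such that every primitive coherent configuration with motion at most $(1/2-\varepsilon)n$ is a Cameron sandwich or refines a Hamming scheme $\mathfrak C(m,1,d)$ with $m\le m_0$?
\end{problem}

\end{document}
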